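\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\Int}{\operatorname{int}}
\numberwithin{equation}{section}

\begin{document}
\title{Braid monodromy and aspherical symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from braid and permutation data, we show that every aspherical strong
filling of a contact $3$-manifold embeds $\pi_1$-injectively in a closed
aspherical symplectic $4$-manifold. This is a symplectic substitute for the
reflection group trick. It gives closed aspherical symplectic $4$-manifolds
whose universal cover is an exotic $\R^4$, others whose universal cover is not
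homeomorphic to $\R^4$, and others which carry exotic smooth structures. Using
covers of the Cartwright--Steger surface, we find all of these with arbitrarily
large Euler number at a fixed distance from the Bogomolov--Miyaoka--Yau line.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Yau, a minimal complex surface of general type with
$c_1^2=3c_2$ is covered by the ball. Stipsicz--Szab\'o \cite{SS} use this to
recognize the Cartwright--Steger surface in a four-manifold given by braid and
permutation data. Such data produce symplectic manifolds at least as readily as
complex ones, and one would like to know what remains of uniformization in the
symplectic category. The familiar closed aspherical symplectic four-manifolds,
such as ball quotients and surface bundles, are covered by the standard $\R^4$.

Among smooth manifolds much more is possible. The reflection group trick of
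Davis \cite{Da} gives closed aspherical four-manifolds which are not covered by
$\R^4$, and Davis--Hayden--Huang--Ruberman--Sunukjian \cite{DHHRS} used it to
find exotic aspherical pairs; see also \cite{Bay}. The trick glues a manifold to
its mirror images and supplies no symplectic form. The usual symplectic caps
\cite{El}, on the other hand, give no control over $\pi_2$.

In Section~\ref{sec:A} we construct symplectic caps which preserve asphericity.
Section~\ref{sec:B} applies them to particular fillings, and the appendix
contains the necessary facts about universal covers. For a compact connected
manifold $X$ we write $U(X)$ for the universal cover of its interior.

\begin{thm}\label{thm:A}
Let $(Y,\xi)$ be a closed connected cooriented contact $3$-manifold. There is a
compact symplectic $4$-manifold $Z$, whose boundary is strongly concave and
consists of two copies of $(Y,\xi)$, with the following property. For every
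compact aspherical oriented smooth $4$-manifold $X$ with $\partial X=Y$, the
closed manifold
\[
 M(X)=X\cup_Y Z\cup_Y X
\]
satisfies:
\begin{enumerate}
\item $M(X)$ is aspherical, and $\pi_1(X)$ injects into $\pi_1(M(X))$.
\item The universal cover of $M(X)$ is homeomorphic (respectively,
diffeomorphic) to $\R^4$ if and only if $U(X)$ is.
\item If $X$ is a strong symplectic filling of $(Y,\xi)$, then its symplectic
form extends over $M(X)$.
\end{enumerate}
\end{thm}

Suitable choices of $X$ give the following examples.

\begin{thm}\label{thm:examples}
Each of the following properties is realized by a closed aspherical symplectic
$4$-manifold $M$.
\begin{enumerate}
\item The universal cover of $M$ is homeomorphic but not diffeomorphic to $\R^4$.
\item The universal cover of $M$ is not homeomorphic to $\R^4$.
\item $M$ is homeomorphic to a smooth manifold $M'$ such that no finite cover of
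$M'$ is symplectic with either orientation.
\item $\pi_1(M)$ contains the fundamental group of any prescribed finite
aspherical $2$-complex. In particular it can have unsolvable word problem.
\end{enumerate}
\end{thm}

We know of no earlier symplectic examples with any of the properties (1)--(3).
The question whether an exotic $\R^4$ can cover a compact manifold goes back to
\cite[Problem~4.79]{Ki}; the point of (1) is that the quotient is symplectic.
(Smooth examples conditional on a proposed exotic four-sphere are described in
\cite{Cond}. Nothing of that kind is used here.)

Since $Z$ depends only on the contact boundary, we can insert arbitrarily large
pieces of covers of the Cartwright--Steger surface at no further cost:

\begin{thm}\label{thm:BMY}
Each property in Theorem~\ref{thm:examples} is realized by a sequence $M_k$ of
closed aspherical symplectic $4$-manifolds for which $3c_2(M_k)-c_1^2(M_k)$ is
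constant and $c_2(M_k)\to\infty$. In particular
$c_1^2(M_k)/c_2(M_k)\to3$.
\end{thm}

Thus uniformization fails, both smoothly and topologically, at slopes
arbitrarily close to three. We do not compute the constant, and we do not settle
the symplectic Bogomolov--Miyaoka--Yau inequality or its case of equality.

\section{The symplectic construction}\label{sec:A}

Call a compact connected $4$-manifold \emph{standard} if the universal cover of
its interior is diffeomorphic to $\R^4$. Suppose that finitely many compact
aspherical $4$-manifolds are glued by identifying, in pairs, disjoint compact
connected $3$-manifolds in their boundaries. The gluing is \emph{admissible} if
each of these $3$-manifolds $N$ satisfies $U(N)\cong\R^3$ and is
$\pi_1$-injective in the $4$-manifold containing it. A connected manifold is
\emph{built from $X$} if it is obtained from standard manifolds and at least one
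copy of $X$ by finitely many admissible gluings. The next statement is proved in
the appendix.

\begin{prop}\label{prop:built}
If $M$ is built from the aspherical manifold $X$, then $M$ is aspherical and
$\pi_1(X)$ injects into $\pi_1(M)$. Moreover $U(M)$ is homeomorphic
(respectively, diffeomorphic) to $\R^4$ if and only if $U(X)$ is.
\end{prop}

It therefore suffices to construct $Z$ so that $M(X)$ is built from $X$.

\subsection{The braid and the branch surface}

By Giroux \cite{Gi}, $(Y,\xi)$ is a simple three-fold cover of the standard
contact sphere, branched along a transverse link. By Bennequin \cite{Be} we may
take this link to be a closed braid. We regard the braid as a loop
$\beta(\vartheta)$, $\vartheta\in\R/2\pi\Z$, of finite subsets of $\C$. Let
$D\subset\C$ be the closed unit disc. The following normal form is a version of
the arc presentations of Cromwell \cite{Cr}.

\begin{lem}\label{lem:braid}
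After an isotopy of $\beta$, there are disjoint closed time intervals
$J_1,\dots,J_n$ and distinct points $a_1,\dots,a_n\in\partial D$ with the
following properties.
\begin{enumerate}
\item During $J_j$ exactly one point of $\beta$ lies in $D$. It meets
$\partial D$ only at the ends of $J_j$, and does so transversally. At all other
times $\beta$ misses $D$.
\item Each component of the closed braid visits $D$ at least twice.
\item Of the $n$ arcs of the closed braid between consecutive visits, the $i$th
stays on the ray $\R_+a_i$ and lasts less than a full turn.
\end{enumerate}
\end{lem}

\begin{proof}
Place the points outside $D$, on distinct rays in the upper half-plane. A
\emph{move} takes one point in along its ray, across $D$, and out along an
unoccupied ray of the upper half-plane. A move which preserves the order of the
points is trivial as a braid. A move which exchanges two neighbors is a standard
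generator or its inverse, according to which of the two is moved. Hence any
braid word is realized by moves. Add trivial moves to return to the initial
position and to move every point at least twice, and perturb the rays to make
them distinct. No arc lasts a full turn, since two points never share a ray.
\end{proof}

Let $\Delta$ be a second copy of the unit disc, and view the $J_j$ as intervals
in $\partial\Delta$. Consider the cone
\[
 S_\Delta=\{(tu,te^{i\vartheta})\mid u\in\beta(\vartheta),\ t\geq0\}
 \cap(D\times\Delta).
\]
It meets $D\times\partial\Delta$ in one arc over each $J_j$. It meets
$\partial D\times\Delta$ transversally in arcs $\{a_i\}\times\gamma_i$, where
$\gamma_i$ is parametrized by
$\vartheta\mapsto e^{i\vartheta}/|u(\vartheta)|$. By Lemma~\ref{lem:braid}(3),
$\gamma_i$ is embedded. It runs from the end of one interval $J_j$ to the
beginning of the next interval used by the same component of the link.

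We close up these arcs by enlarging $\Delta$. Choose disjoint intervals
$J_j^+\subset\partial\Delta$ containing $J_j$ in their interiors. If a component
of the link uses $J_{j_1},\dots,J_{j_k}$ in this order, attach a disc $P^+$ to
$\Delta$ along $J^+_{j_1},\dots,J^+_{j_k}$. We do this so that the union is
oriented and the intervals occur on $\partial P^+$ in the reverse cyclic order.
Inside $P^+$ there is a $2k$-gon $P$ whose sides are alternately the $J_{j_s}$
and \emph{free} sides. Each free side joins the two ends of an arc $\gamma_i$
and completes it to a smooth simple closed curve $c_i$.

Extend $S_\Delta$ smoothly over $P$ by the graph of a map $P\to D$ which sends
the free side of $c_i$ to $a_i$, is transverse to $\partial D$, and sends all
points off the free sides to $\Int D$. Such a map is first defined near
$\partial P$ and then extended using the convexity of $D$.

Doing this for all components gives a compact connected surface $F$, which is
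not a disc, and a surface $S\subset D\times\Int F$. Let $\Sigma=F\cup F'$ be a
closed oriented surface, where $F'$ is connected of genus two. Away from the
vertex of the cone, $S\subset D\times\Sigma$ is smooth and its projection to
$\Sigma$ is an immersion. Its boundary is
\begin{equation}\label{eq:boundary}
 \partial S=\bigcup_{i=1}^n\{a_i\}\times c_i .
\end{equation}
Each $c_i$ is nonseparating: it crosses some $J_j^+$ exactly once, and the ends
of $J_j^+$ can be joined in $F'$.

\subsection{The branched cover}

Over $D\times\Delta$ take the cone on the covering $Y\to S^3$.

The part of $S$ in $D\times P^+$ is an unknotted disc in a four-ball. Indeed,
over a slightly smaller polygon than $P$ it is a section with values in
$\Int D$, and so is isotopic to the zero section. Over each remaining rectangle
of $P^+$ the pair is the product of an interval with a three-ball containing an
unknotted arc, and adding these collars does not change the pair. Take over
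$D\times P^+$ the double branched cover together with one trivial sheet; this is
a union of two four-balls. Over $D\times J_j^+$ both coverings are the simple
three-fold cover of a three-ball branched along an unknotted arc, so we can glue
them.

It remains to extend the cover over $D\times F'$. For
$a\in\partial D\setminus\{a_1,\dots,a_n\}$ it is unbranched over
$\{a\}\times F$, so the product of the monodromies along the components of
$\partial F$ is even. Every even element of $S_3$ is a commutator. We use one
handle of $F'$ to extend the monodromy, and the other to make it transitive on
$F'$.

Choose an area form $\omega_\Sigma$ which is standard on $\Delta$, and put
$\omega=\omega_D+\lambda\omega_\Sigma$. For large $\lambda$ the surface $S$ is
symplectic away from the vertex; near the vertex this follows from homogeneity.
Fix such a $\lambda$. Remove a small open ellipsoid
$E=\{|u|^2+\lambda|v|^2<\rho\}\subset D\times\Delta$, and write
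\[
 p\colon W\longrightarrow(D\times\Sigma)\setminus E
\]
for the resulting cover. The radial Liouville field is tangent to $S$ near
$\partial E$. After rescaling $v$, the boundary $\partial E$ is the standard
contact sphere, and $S\cap\partial E$ is the transverse closure of $\beta$ in a
thin neighborhood of the circle $u=0$. Thus $\partial W$ consists of $Y$ and of
\[
 \partial_+W=p^{-1}(\partial D\times\Sigma).
\]
For $a\notin\{a_1,\dots,a_n\}$ we call $p^{-1}(\{a\}\times\Sigma)$ a
\emph{page}. It is a connected unbranched three-fold cover of $\Sigma$, and has
genus at least three.

\begin{prop}\label{prop:W}
Let $X$ be aspherical with $\partial X=Y$. Then $W(X)=X\cup_YW$ is built from
$X$, and every page is $\pi_1$-injective in $W(X)$.
\end{prop}

\begin{proof}
The projection $W\to\Sigma$ sends $Y$ into the disc $\Delta$, so it extends to a
map
\[
 q\colon W(X)\longrightarrow\Sigma .
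\]
On a page $q$ is a covering map, which proves the second assertion.

The part of $W(X)$ over $\Delta$ is $X$ with a collar. The part over $F$ is
obtained from it by gluing on four-balls along three-balls. The part over $F'$
is the product of $D$ and a surface with boundary, hence is standard. It is
attached along solid tori whose cores cover the components of $\partial F$.
These components are essential in $\Sigma$, so this gluing is admissible as
well.
\end{proof}

Next we fix coordinates near the branch curves \eqref{eq:boundary}. Let
$I_i\subset\partial D$ be disjoint intervals centered at the $a_i$, with
coordinate $x\in[-1,1]$. Let $A_i\subset F$ be an annulus around
$c_i=\{y=0\}$ with coordinates
\[
 (\theta,y)\in(\R/\ell\Z)\times[-2,2],\qquad
 \lambda\omega_\Sigma=d\theta\wedge dy ,
\]
where $\ell>0$ is small. The monodromy along $c_i$ commutes with the meridional
transposition. Hence the cover of $I_i\times A_i$ consists of a trivial sheet
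and a solid torus
\begin{equation}\label{eq:V}
 V_i=\{(\theta,z)\in\R\times\C\mid z^2=x+iy,\ |x|\le1,\ |y|\le2\}
 \big/\,(\theta,z)\sim(\theta+\ell,\pm z).
\end{equation}
The sign depends on $i$ and will play no role.

\begin{lem}\label{lem:form}
There is a symplectic form on $W$ for which $(Y,\xi)$ is a strongly concave
boundary component, and which equals $p^*\omega$ outside a small neighborhood of
the ramification surface. Its restriction to $V_i$ is
\begin{equation}\label{eq:Omega}
 d\theta\wedge dy+d\bigl(f(|z|)\operatorname{Im}(\bar z\,dz)\bigr),
\end{equation}
where $f$ vanishes for $|z|^2\ge\frac12$.
\end{lem}

\begin{proof}
This is the usual argument for branched covers (compare \cite{Au}), with
boundary conditions. The form $p^*\omega^2$ is nonnegative and vanishes exactly
on the ramification surface. Let $\tau$ be a one-form supported near this
surface and vanishing at its points, such that $d\tau$ is positive on the
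oriented normal planes $\ker dp$. Then $p^*\omega\wedge d\tau>0$ along the
ramification surface. By compactness, $p^*\omega+\varepsilon\,d\tau$ is
symplectic for all small $\varepsilon>0$.

Such forms $\tau$ exist locally and can be patched by a partition of unity, so
we may prescribe $\tau$ near $\partial W$. On $V_i$ we take a rotationally
symmetric multiple of $\operatorname{Im}(\bar z\,dz)$. Near $\partial E$ write
$\omega=d(e^t\alpha)$, and take $\tau=e^t\tau_Y$ for a one-form $\tau_Y$ of the
same kind on $Y$. The symplectic form near $Y$ is then
$d\bigl(e^t(p^*\alpha+\varepsilon\tau_Y)\bigr)$. By definition,
$p^*\alpha+\varepsilon\tau_Y$ is a contact form for the contact branched cover
$(Y,\xi)$.
\end{proof}

\subsection{Symmetries of the boundary}\label{ss:blocks}

Put $Q_i=p^{-1}(I_i\times\Sigma)$. Outside these blocks, $\partial_+W$ is a
union of products of a page and an interval. In this subsection we drop the
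index $i$. Write $\Omega$ for the restriction of the symplectic form to $Q$, and
$\Sigma_\pm$ for the pages at $x=\pm1$.

The closure of $Q\setminus V$ is a product $G\times[-1,1]$, on which $\Omega$ is
pulled back from an area form on the compact surface $G$. This surface is
connected, since $c$ is nonseparating and the cover is connected over $F'$.

\begin{lem}\label{lem:kappa}
\begin{enumerate}
\item There is an orientation-reversing diffeomorphism $\kappa\colon Q\to Q$
with $\kappa^*\Omega=\Omega$ and $x\circ\kappa=-x$, which on $V$ is given by
$(\theta,z)\mapsto(-\theta,iz)$.
\item For small $\delta>0$ there is a symplectomorphism
$\psi\colon\Sigma_+\to\Sigma_-$ which maps
$V\cap\Sigma_+\cap\{|y|\le\frac32\}$ into $V\cap\Sigma_-$, and there covers
$(\theta,y)\mapsto(\theta,y+\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $G$ is connected, the classification of surfaces and Moser's theorem show
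that every germ of a symplectomorphism of $G$ along $\partial G$ extends over
$G$. The germ may permute the boundary components.

The map $(\theta,z)\mapsto(-\theta,iz)$ is compatible with the identification in
\eqref{eq:V}. It covers $(x,\theta,y)\mapsto(-x,-\theta,-y)$ and preserves
\eqref{eq:Omega}. Near $\partial G\times[-1,1]$ it has the form
$(b,x)\mapsto(k(b),-x)$ for a symplectic germ $k$. Extending $k$ over $G$ proves
(1).

The two double covers $V\cap\Sigma_\pm\to A$ are isomorphic, since they agree
over $y=2$. Extend an isomorphism over $G$ to obtain a symplectomorphism
$\Sigma_+\to\Sigma_-$. As $c$ is nonseparating, $d\theta$ extends to a closed
one-form on $\Sigma$. Hence $\partial_y$ extends to a symplectic vector field on
$\Sigma$. Lift this field to $\Sigma_-$ and compose with its time-$\delta$ flow.
\end{proof}

Let $N$ be the closed $3$-manifold obtained from $Q$ by gluing its two ends with
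$\psi$. It inherits the two-form $\Omega$. The region
\begin{equation}\label{eq:Vprime}
 V'=V\cap\bigl\{\,|y-\tfrac\delta2(1-x)|\le1\,\bigr\}
\end{equation}
closes up to a smooth submanifold $N^{\rm in}\subset N$. The closure
$N^{\rm out}$ of its complement fibers over the circle, with fiber
diffeomorphic to $G$. On their common boundary we have
\[
 \Omega=d\theta\wedge dy=-\tfrac\delta2\,d\theta\wedge dx\neq0 .
\]
This boundary is therefore a union of \emph{symplectic} tori.

\subsection{Closing the boundary}

Near a page, $W$ is the symplectic product of the page and a piece of $D$. For
each $i$ attach a band to $D$, with its feet on the two sides of $I_i$. Over it
attach the product of the band and a page, using the identity at one foot and
$\psi_i$ at the other. Denote the resulting symplectic manifold by $W_\psi$. Its
boundary consists of $Y$, the manifolds $N_1,\dots,N_n$ of
Subsection~\ref{ss:blocks}, and one more component $N_0$ which runs over all the
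bands. Together with its two-form, $N_0$ is the mapping torus of a
symplectomorphism of a page.

Define $W_{\psi'}$ in the same way, using the symplectomorphisms
\[
 \psi_i'=\kappa_i\psi_i^{-1}\kappa_i^{-1}\colon\Sigma_+\longrightarrow\Sigma_- ,
\]
and denote its new boundary components by $N_0',\dots,N_n'$. For $i\geq1$ the
map $\kappa_i$ induces an orientation-reversing diffeomorphism $N_i\to N_i'$
which preserves the two-forms.

\begin{lem}\label{lem:inject}
The manifold $X\cup_YW_\psi$ is built from $X$, and $N_0$, $N_i^{\rm out}$ and
$N_i^{\rm in}$ are $\pi_1$-injective in it. The same holds for
$X\cup_YW_{\psi'}$ and the submanifolds $N_0'$, $\kappa_i(N_i^{\rm out})$ and
$\kappa_i(N_i^{\rm in})$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:W}, attaching the bands is an admissible gluing. It
presents $X\cup_YW_\psi$ as a graph of spaces with one vertex space $W(X)$ and
$n$ loops. Both $N_0$ and $N_i^{\rm out}$ fiber over the circle. The fiber is a
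page or an essential subsurface of a page, so it is $\pi_1$-injective. The base
circle maps to a loop of infinite order in the graph. Hence these two manifolds
are $\pi_1$-injective.

The core of the solid torus $V_i'$ is mapped by $q$ to $c_i$, so $V_i'$ is
$\pi_1$-injective in $W(X)$. Its universal cover is the product of $\R$ and an
octagon, and has two boundary strips over $x=1$ and two over $x=-1$. The
universal cover of $N_i^{\rm in}$ consists of copies of this product glued along
the strips, in the pattern of a four-valent tree. We claim that the natural map
from this tree to the Bass--Serre tree of $X\cup_YW_\psi$ is locally injective.

Strips over $x=1$ and strips over $x=-1$ lead into opposite ends of the band.
Suppose that the two strips over $x=1$ lie in the same lift of $\Sigma_+$ to the
universal cover of $W(X)$. Join two points $(\theta,z)$ and $(\theta,-z)$ of
$V_i'\cap\Sigma_+$ by a path in $V_i'$ with $\theta$ constant. By assumption
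this path is homotopic in $W(X)$, relative to its ends, to a path in $\Sigma_+$.
Its image under $q$ is a loop in the segment $\{\theta\}\times[-2,2]$, and so is
null-homotopic. Since $q|_{\Sigma_+}$ is a covering map, the two endpoints must
coincide, which is false. The same argument applies over $x=-1$, proving the
claim.

A locally injective map of trees is injective. An element of
$\pi_1(N_i^{\rm in})$ which dies in $X\cup_YW_\psi$ therefore fixes the
four-valent tree. It then lies in $\pi_1(V_i')$ and is trivial. The proof for
$W_{\psi'}$ is the same, with $\kappa_i(V_i')$ in place of $V_i'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Two symplectic manifolds can be glued along boundary components by any
orientation-reversing diffeomorphism which matches the restrictions of the
symplectic forms; see \cite[Section~2]{El}. We use this twice.

First we cap $N_0$ and $N_0'$, in the spirit of \cite{El}. The
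symplectomorphism group of a closed surface of genus at least three is perfect
\cite{KoM}. Writing the inverse of the monodromy of $N_0$ as a product of
commutators gives a flat symplectic surface bundle over a surface of positive
genus with one boundary component. The sum of the area forms of the fiber and
the base makes this bundle a symplectic cap for $N_0$. The cap is standard and
has $\pi_1$-injective boundary, so by Lemma~\ref{lem:inject} it is attached
admissibly. We treat $N_0'$ in the same way.

Next glue the two capped manifolds by the maps $\kappa_i\colon N_i\to N_i'$,
$i=1,\dots,n$, and call the result $Z_1$. Each component $T$ of
$\partial N_i^{\rm in}$ is a symplectic torus in $Z_1$. It is two-sided in the
two-sided hypersurface $N_i$, so its normal bundle is trivial. Along each $T$
form the symplectic sum \cite{G2} with a suitably scaled copy of
$T^2\times T^2$, along $T^2\times\{pt\}$. This defines $Z$. It does not depend
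on $X$, and its boundary consists of two strongly concave copies of $(Y,\xi)$.
Assertion (3) follows, after rescaling the form on $Z$ and inserting pieces of
the symplectization.

Let $M^\circ$ be the complement in $X\cup Z_1\cup X$ of open tubular
neighborhoods of the tori. It is obtained by gluing two manifolds built from $X$
along slightly shrunken copies of the $N_i^{\rm in}$ and $N_i^{\rm out}$. The
descriptions above show that the interiors of these $3$-manifolds are covered by
$\R^3$. By Lemma~\ref{lem:inject} the gluing is admissible.

Consider a component $T\times S^1$ of $\partial M^\circ$. The torus $T$ is
$\pi_1$-injective in $N_i^{\rm out}$, hence in $M^\circ$, and its fundamental
group maps trivially to that of the graph of the gluing. The meridian $S^1$
crosses $N_i^{\rm in}$ once and $N_i^{\rm out}$ once, so it maps to a loop of
infinite order in this graph. Thus $T\times S^1$ is $\pi_1$-injective in
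$M^\circ$.

Finally, $M(X)$ is obtained from $M^\circ$ by attaching copies of
$T^2\times(T^2\setminus\Int D^2)$. These are standard and have
$\pi_1$-injective boundary. Hence $M(X)$ is built from $X$, and
Proposition~\ref{prop:built} gives (1) and (2).
\end{proof}

\section{The examples}\label{sec:B}

For a framed Legendrian knot $k$, let $\tw(k)$ be its contact framing minus the
given framing. To \emph{glue along} two framed knots in the boundary of an
oriented four-manifold means to identify their tubular neighborhoods in the
boundary, respecting the framings and reversing the orientation.

\begin{lem}\label{lem:round}
Let $k_1,k_2$ be disjoint framed Legendrian knots in the boundary of a possibly
disconnected strong (or weak) filling. If $\tw(k_1)+\tw(k_2)\geq0$, then gluing
along them gives a strong (or weak) filling.
\end{lem}

\begin{proof}
The gluing amounts to attaching a one-handle with feet on $k_1$ and $k_2$,
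followed by a two-handle along the connected sum of the knots over it. The
Legendrian connected sum has $\tw=\tw(k_1)+\tw(k_2)+1$, and after stabilizing it
we have $\tw=1$. Both handles are then Weinstein handles \cite{G3}; for weak
fillings see \cite{EH}.
\end{proof}

\subsection{A filling covered by an exotic $\R^4$}

We arrange ribbon $\R^4$'s in the style of Bi\v zaca--Gompf \cite{BG}
periodically, so that they share one chain of handles. The way we detect the
exotic structure is due to Gadgil \cite{Ga}; see also \cite{EHL}.

Let $H=S^1\times D^3$. It is a strong filling of
$\bigl(S^1\times S^2,\ker(h\,d\theta+r^2d\varphi)\bigr)$, where $(r,\varphi,h)$
are cylindrical coordinates on $D^3$. The characteristic foliations of the tori
$h=\mathrm{const}$ are linear, and their slopes $d\varphi/d\theta=-h/r^2$ take
all real values. On a closed leaf the contact framing is the framing given by
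the torus.

Let $R$ be the product of the trefoil exterior and an interval. It is the
exterior of a ribbon disc for the square knot. Thus there is a framed meridian
$m\subset\partial R$ such that attaching a two-handle along $m$ gives $D^4$. The
trefoil exterior is the union of two solid tori along an annulus, so $R$ is
obtained by gluing two copies of $H$ along torus knots with their torus
framings. By the preceding paragraph and Lemma~\ref{lem:round}, $R$ is a strong
filling.

We need a second filling of $\partial R$. By \cite{El}, every weakly convex
boundary component can be capped symplectically. The cap can be chosen with
$b_2^+>0$: first attach a Weinstein handle along a knot with $\tb=3$ in a
Darboux ball, creating a surface of square two. Now $\partial R$ fibers over the
circle with fiber of genus two, so by \cite{ET} the product
$\partial R\times[-1,1]$ is symplectic with two weakly convex ends. Capping the
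end at $-1$ gives a weak filling $R^*$ of some contact structure on
$\partial R$, with $b_2^+(R^*)>0$.

\begin{lem}\label{lem:pattern}
For every $k\geq1$ the solid torus $J^1S^1$ contains a Legendrian knot $P_k$ of
winding number zero with $\tb(P_k)=2k-1$, which becomes an unknot under the
unknotted, untwisted embedding of the solid torus in $S^3$.
\end{lem}

\begin{proof}
Stretch the two-cusped front of the unknot around the annulus $S^1\times\R$
until its cusps pass through each other. This gives the Whitehead pattern, with
two cusps and two positive crossings. Stack $k$ copies at disjoint heights,
oriented so that adjacent strands of consecutive copies are parallel, and join
consecutive copies by one crossing. The resulting front has $2k$ cusps and
$3k-1$ positive crossings, so $\tb=2k-1$. In $S^3$ the joining crossings are
nugatory, and the knot is a connected sum of $k$ unknots.
\end{proof}

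Take three Legendrian circles $S^1\times\{pt\}\subset\partial H$ on the torus
$h=0$. Their contact framings are the product framings. Denote the first by
$\mu$, with this framing. Replace the other two by copies $\nu,\nu'$ of $P_k$,
with their Seifert framings. Thus
\[
 \tw(\mu)=0,\qquad \tw(\nu)=\tw(\nu')=2k-1,
\]
and $\nu,\nu'$ are null-homotopic in $H$. Choose Legendrian representatives of
$m$ for the contact structures filled by $R$ and by $R^*$, and fix $k$ so large
that $\tw(m)+2k-1\geq0$ for both.

Let $X$ be obtained from $H\sqcup R$ by gluing along $\mu,\nu$ and along
$m,\nu'$. By Lemma~\ref{lem:round} it is a strong filling, and its boundary is
connected.

\begin{prop}\label{prop:exotic}
The manifold $X$ is homotopy equivalent to a circle, and $U(X)$ is homeomorphic
but not diffeomorphic to $\R^4$.
\end{prop}

\begin{proof}
Consider the infinite cyclic cover $\widetilde X$ made of copies $H_j,R_j$
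$(j\in\Z)$, in which $\mu_j$ is glued to $\nu_{j+1}$ and $m_j$ to $\nu_j'$. Let
$X_{a,b}$ be the union of the pieces with $a\le j\le b$.

Attaching a two-handle to $X_{a,b}$ along $\mu_b$ gives $D^4$. Indeed, it turns
$H_b$ into a four-ball in whose boundary $\nu_b\cup\nu_b'$ is a zero-framed
unlink. The result is therefore the boundary sum of $R_b$ with a two-handle
along $m_b$ and, if $b>a$, of $X_{a,b-1}$ with a two-handle along $\mu_{b-1}$.
The claim follows by induction.

Thus $X_{a,b}$ is a slice disc exterior with meridian $\mu_b$. It has the
homology of a circle, and $\mu_b$ normally generates both $\pi_1(X_{a,b})$ and
$\pi_1(\partial X_{a,b})$. Since $\mu_b$ is null-homotopic in $H_{b+1}$, the
manifold $\widetilde X$ is simply connected and acyclic, hence contractible.

Let $X^-_{a,b}$ be $X_{a,b}$ with an open collar removed. Every compact subset
of $\Int\widetilde X$ lies in a set of this form. The complement of $X^-_{a,b}$
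consists of the collar and of the remaining $H_j,R_j$, glued in the pattern of a
tree. The fundamental group of the collar dies, because $\mu_b$ dies in
$H_{b+1}$. The curve $\mu_{a-1}$ lies in the collar, every other remaining
$\mu_j$ dies in $H_{j+1}$, and $m_j$ dies in $H_j$. These curves normally
generate the groups of their pieces, so the complement is simply connected.
Hence $U(X)=\Int\widetilde X$ is simply connected at infinity, and by Freedman
\cite{Fr} it is homeomorphic to $\R^4$.

Suppose that it is diffeomorphic to $\R^4$. Then a slightly shrunken copy
$R_0^-$ of $R_0$ lies in the interior of a smooth four-ball $B$, and $B$ lies in
the interior of some $X_{a,b}$. Replace $R_0^-$ by $R^*$. By
Lemma~\ref{lem:round} and the choice of $k$, this turns $X_{a,b}$ into a weak
filling. Close it up with a symplectic cap having $b_2^+>0$. The three-sphere
$\partial B$ separates $R^*$ from the cap. We have obtained a closed symplectic
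four-manifold which is a connected sum of two manifolds with $b_2^+>0$,
contradicting Taubes \cite{Ta}.
\end{proof}

\subsection{Corks and two-complexes}

Let $C$ be the Akbulut cork \cite{Ak}. It is a compact contractible Stein domain
whose boundary is not simply connected. There are an involution $f$ of
$\partial C$ and a Legendrian knot $\gamma\subset\partial C$ with
$\tb(\gamma)=0$, such that $f(\gamma)$ bounds a smooth disc in $C$ \cite{AM}.
The involution extends to a homeomorphism of $C$ \cite{Fr}. The filling used for
(3) below is a variant of the manifolds of \cite{HP,DHHRS}.

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
In each case we apply Theorem~\ref{thm:A} to an aspherical strong filling $X$.
For (1) we use Proposition~\ref{prop:exotic}. For (2) we take $X=C$, whose
interior is not simply connected at infinity.

For (3), let $T_0$ be a torus with an open disc removed. The knot
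$\partial T_0\times\{0\}$ in the boundary of $T_0\times D^2$, with the product
framing, is the attaching circle of the Stein two-handle of $T^2\times D^2$
\cite{G3}. It therefore has a Legendrian representative with $\tw=1$. Glue it to
$\gamma$, where $\gamma$ has framing $+1$ and so $\tw(\gamma)=-1$. By
Lemma~\ref{lem:round} we get a strong filling, homotopy equivalent to $T^2$. Let
$X$ be its boundary sum with the disc bundle over $T^2$ of Euler number $-1$,
which is Stein \cite{G3}.

Let $M'$ be obtained from $M(X)$ by regluing both copies of $C$ by $f$. It is
homeomorphic to $M(X)$. After the regluing $\gamma$ bounds a smooth disc, which
caps off $T_0$. Hence $M'$ contains four disjoint smooth tori, two of square
$+1$ and two of square $-1$. Every finite cover of $M'$, with either
orientation, thus has $b_2^+\geq2$ and contains a smooth torus of positive
square. By the adjunction inequality \cite{KM} all its Seiberg--Witten
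invariants vanish, so by \cite{Ta} it is not symplectic.

For (4), we may assume that the given complex has one vertex. Attach Weinstein
two-handles to a boundary sum of copies of $H$ along Legendrian knots
representing the relators. This gives a strong filling homotopy equivalent to
the complex. Finite aspherical two-complexes whose groups have unsolvable word
problem were constructed in \cite{CM}.
\end{proof}

\subsection{Covers of the Cartwright--Steger surface}

The Cartwright--Steger surface is a ball quotient $\Pi\backslash\mathbb B^2$
with $\chi=3$ and $\sigma=1$. It contains immersed totally geodesic complex
curves \cite{CKY}. For earlier uses of this surface in symplectic geography see
\cite{ASY}.

\begin{prop}\label{prop:CS}
There is a connected contact $3$-manifold with a sequence of strong fillings
$L_k$, each standard in the sense of Section~\ref{sec:A}, such that
$\chi(L_k)\to\infty$ and $\chi(L_k)-3\sigma(L_k)$ is constant.
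\end{prop}

\begin{proof}
Let $\Lambda<\Pi$ be the stabilizer of a complex geodesic on which it acts
cocompactly. Let $\Gamma$ be the quotient curve and $g$ its genus. The subgroup
$\Lambda$ has infinite index and is an intersection of subgroups of finite index
\cite{Ber}. Hence $\Gamma$ embeds in finite covers of the Cartwright--Steger
surface of degrees $d_k\to\infty$. In each of them $\Gamma^2=1-g$, by
proportionality. Let $L_k$ be the complement of an open tubular neighborhood of
$\Gamma$ in the $k$th cover. Then
\[
 \chi(L_k)=3d_k+2g-2,\qquad \sigma(L_k)=d_k+1 .
\]

With the K\"ahler form, the boundary of $L_k$ is concave. It is the circle
bundle $P$ of Euler number $1-g$, with its Boothby--Wang contact structure. We
make it convex using the collar of McDuff \cite{Mc}. The manifold $P$ is a
quotient of $\mathrm{SL}_2(\R)$, so it has a coframe
$\alpha_0,\alpha_1,\alpha_2$, with $\alpha_0$ a Boothby--Wang form, such that
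\[
 d\alpha_0=\alpha_1\wedge\alpha_2,\qquad
 d\alpha_1=-\alpha_2\wedge\alpha_0,\qquad
 d\alpha_2=-\alpha_0\wedge\alpha_1 .
\]
The form $d\bigl(t\alpha_0+(1-t)\alpha_1\bigr)$ on $[0,1]\times P$ has square
$2\,dt\wedge\alpha_0\wedge\alpha_1\wedge\alpha_2$, and both ends are convex.
Gluing the end $t=1$ to $L_k$, after rescaling, makes $L_k$ a strong filling of
$(-P,\ker\alpha_1)$.

Finally, $\Int L_k$ is covered by the complement in $\mathbb B^2$ of a locally
finite family of disjoint complex geodesics. On each of these, the distance from
a generic point has a single critical point, a nondegenerate minimum. The
complement therefore consists of a zero-handle and one-handles
\cite[Section~6.2]{GS}, and its universal cover is diffeomorphic to $\R^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BMY}]
Let $X$ be one of the fillings used in the proof of
Theorem~\ref{thm:examples}. The boundary sums $X\natural L_k$ are built from $X$
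and are strong fillings of one contact manifold. We can therefore use the same
$Z$ for all the manifolds $M_k=M(X\natural L_k)$. By
Proposition~\ref{prop:built}, the proof of Theorem~\ref{thm:examples} applies to
each $M_k$. By additivity of the Euler characteristic and the signature,
$c_2(M_k)=\chi(M_k)$ tends to infinity, while
\[
 3c_2(M_k)-c_1^2(M_k)=\chi(M_k)-3\sigma(M_k)
\]
is independent of $k$.
\end{proof}

\appendix

\section{Admissible gluings and end sums}

The argument below is modeled on the use of hierarchies to identify the
universal covers of Haken manifolds; compare \cite{Fo}.

Let $A$ be a smooth four-manifold with boundary $\R^3$. Adding a half-space to
$A$ gives a manifold diffeomorphic to $\Int A$, in which the half-space is a
tubular neighborhood of a ray. Gluing two such manifolds along their boundaries
therefore gives an end sum of their interiors.

We use the following facts about oriented smooth manifolds homeomorphic to
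$\R^4$; see \cite[Appendix]{G1} and \cite{CG}. Their finite and countable end
sums are homeomorphic to $\R^4$, and do not depend on the rays, the order or the
grouping of the summands. The standard $\R^4$ is the unit, and no other element
has an inverse.

\begin{proof}[Proof of Proposition~\ref{prop:built}]
By induction it suffices to consider one admissible gluing, of manifolds $X_j$,
with connected result $M$. By Bass--Serre theory each $\pi_1(X_j)$ injects into
$\pi_1(M)$. The manifold $U=U(M)$ is cut by a locally finite family of disjoint,
properly embedded copies of $\R^3$ into open pieces $U_v$. Each piece is a copy
of some $U(X_j)$, and the dual graph is a tree. In particular $U$ is
contractible. We show that $U$ is homeomorphic (or diffeomorphic) to $\R^4$ if
and only if every $U_v$ is.

Suppose that every $U_v$ is homeomorphic (or diffeomorphic) to $\R^4$. The open
subset of $U$ corresponding to a finite subtree is an iterated end sum of
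pieces, so it has the same property. So does $U$, being an increasing union of
such subsets. This follows from \cite{Br} in the topological case, and from the
disc theorem in the smooth case.

Conversely, suppose that $U$ is homeomorphic to $\R^4$, and fix $v$. Let $A$ be
the closure of $U_v$, and let $E_s$ be the closures of the components of
$U\setminus A$. By the Tietze theorem, the identity of $\partial E_s=\R^3$
extends to a proper map $E_s\to\R^3\times[0,\infty)$. Together with the identity
of $A$, these maps give a proper map of degree one from $U$ to the union of $A$
and the half-spaces, which is diffeomorphic to $U_v$.

Over any connected neighborhood of infinity in $U_v$, one component of the
preimage maps with degree one, and hence surjectively on fundamental groups.
Since $U$ is simply connected at infinity, so is $U_v$. By \cite{Fr}, $U_v$ is
homeomorphic to $\R^4$. The same argument applies to each $\Int E_s$. We now
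have
\[
 U\cong U_v\,\natural\,\bigl(\natural_s\Int E_s\bigr).
\]
If $U$ is diffeomorphic to $\R^4$, then $U_v$ has an inverse under end sum, and
so it is diffeomorphic to $\R^4$ as well.
\end{proof}

\end{document}
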